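\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\op}{\operatorname}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Symplectic capacities of 4d centrally symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gromov width of a centrally symmetric convex body in $\R^4$ equals its Ekeland-Hofer-Zehnder capacity. It follows that all normalized symplectic capacities agree on such bodies, which is the four-dimensional case of the symmetric strong Viterbo conjecture. The statement is false without the symmetry. We show that a ball embeds unless it is obstructed by a punctured holomorphic curve in the resolution of $\C^2/\pm1$, and that convexity excludes all such curves.
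\end{abstract}

\section{Introduction and main results}

Viterbo's conjecture is now known to be false, but it has remained open for centrally symmetric bodies. We prove its strong form for these bodies in dimension four.

\subsection{Viterbo's conjecture for symmetric bodies}

Give $\R^{2n}=\C^n$ the Liouville form $\lambda_0=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ and the symplectic form $\omega_0=d\lambda_0$. Write
\[
B(a)=\{\pi|z|^2\le a\},\qquad Z(a)=\{\pi|z_1|^2\le a\}.
\]
A {\bf normalized capacity} is an invariant which is monotone under symplectic embeddings, scales like area, and takes the value $a$ on both $B(a)$ and $Z(a)$. The smallest one is the {\bf Gromov width} $c_{\op{Gr}}$, the supremum of those $a$ for which $B(a)$ embeds. The largest one is the {\bf cylindrical capacity} $c_Z$. In between lies the {\bf Ekeland-Hofer-Zehnder capacity} $c_{\op{EHZ}}$. For a smooth convex body this is the least action of a closed characteristic on the boundary.

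Viterbo \cite{viterbo} conjectured that $c(K)^n\le n!\op{vol}(K)$ for every convex body $K$ and every normalized capacity $c$. The strong form of the conjecture says that all normalized capacities of $K$ coincide. Haim-Kislev and Ostrover \cite{hko} disproved both, using a Lagrangian product of two pentagons in $\R^4$. Their example is not centrally symmetric, which leaves the following; see \cite{hko}, \cite{ct} and \cite[Conj.\ 3.1]{slp}.

\begin{conjecture}[symmetric strong Viterbo conjecture]
\label{conj:sym}
If $K\subset\R^{2n}$ is a convex body with $K=-K$, then all normalized capacities of $K$ are equal.
\end{conjecture}

This class of bodies contains those relevant to the symmetric Mahler conjecture \cite{ako}. Equality of capacities is known for convex bodies invariant under the Hopf circle action \cite{ghr}, and for smooth bodies close to the ball \cite{edtmair,abe}. It was recently proved for symmetric polar products \cite{polar}; see also \cite{slp} for symmetric Lagrangian products. Chaidez and Tanny \cite{ct} study the volume inequality under a stronger finite symmetry, and list the centrally symmetric case as open. Finally, Abbondandolo, Edtmair and Kang \cite[Cor.\ 1]{aek} showed that
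\begin{equation}
\label{eqn:aek}
c_Z(K)=c_{\op{EHZ}}(K)
\end{equation}
for every convex body in $\R^4$. So what is missing in dimension four is the construction of a large ball.

\subsection{The main theorem}

\begin{theorem}
\label{thm:main}
If $K\subset\R^4$ is a convex body with $K=-K$, then
\[
c_{\op{Gr}}(K)=c_{\op{EHZ}}(K).
\]
\end{theorem}

Combining this with \eqref{eqn:aek}, and comparing volumes, we obtain:

\begin{corollary}
Conjecture~\ref{conj:sym} holds for $n=2$. In particular $c(K)^2\le2\op{vol}(K)$ for every normalized capacity $c$ and every centrally symmetric convex body $K\subset\R^4$.
\end{corollary}

\subsection{Curves and obstructions}
\label{sec:curves}

By monotonicity and scaling, it suffices to prove Theorem~\ref{thm:main} for a Hausdorff dense set of bodies. So from now on $\partial K$ is smooth with positive definite second fundamental form, and the contact form $\lambda$ induced by $\lambda_0$ on
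\[
Y=\partial K/\pm1
\]
is nondegenerate. Let $R$ be its Reeb vector field and $\xi=\ker\lambda$. Let $W=\mathcal O(-2)$ be the minimal resolution of $\C^2/\pm1$, and let $E\subset W$ be the exceptional sphere. We write $W=W_0\cup([0,\infty)\times Y)$ with $W_0$ a closed disk bundle, and let $s$ denote the coordinate on $[0,\infty)$.

\begin{definition}
Let $\lambda'$ be a nondegenerate contact form on $Y$, homotopic to $\lambda$ through contact forms. An almost complex structure $J$ on $W$ with $c_1=0$ is {\bf $\lambda'$-admissible} if:
\begin{itemize}
\item Near infinity, $J$ is $s$-invariant, preserves $\ker\lambda'$, and sends $\partial_s$ to the Reeb vector field of $\lambda'$.
\item $J$ is tamed by a symplectic form which equals $d(e^s\lambda')$ near infinity.
\end{itemize}
A {\bf curve} $C$ is a nonconstant finite energy $J$-holomorphic map from a connected punctured Riemann surface to $W$. Its {\bf action} $\A(C)$ is the sum of the periods of its asymptotic orbits.
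\end{definition}

When we call $J$ {\bf generic}, the perturbation takes place in a relatively compact open set which meets every closed curve and every curve with $C\cdot E\neq0$.

\begin{theorem}
\label{thm:bound}
(proved in \S\ref{sec:proofbound})
If $J$ is a generic $\lambda$-admissible almost complex structure, then every curve satisfies
\[
\A(C)\ge\tfrac12c_{\op{EHZ}}(K)\,|C\cdot E|.
\]
\end{theorem}

\begin{theorem}
\label{thm:obstruction}
(proved in \S\ref{sec:proofobstruction})
Suppose that $B(a)$ does not symplectically embed in $\op{int}(K)$, and let $a'>a$. Then there are a generic $\lambda$-admissible $J$ and a curve $C$ with
\[
0<\A(C)\le\tfrac12a'\,|C\cdot E|.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
If $B(a)$ does not embed, the two theorems give $a'\ge c_{\op{EHZ}}(K)$ for all $a'>a$. Hence $c_{\op{Gr}}\ge c_{\op{EHZ}}$. The reverse inequality always holds.
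\end{proof}

The proofs adapt several known ideas. Theorem~\ref{thm:bound} is a bend-and-break argument. Curves are moved using automatic transversality \cite{wendl}, and cusps are handled by a punctured version of Shevchishin's saddle point property \cite{shev}. Theorem~\ref{thm:obstruction} is a Nakai-Moishezon criterion in the spirit of \cite{mp}. It starts from Sullivan's duality \cite{sullivan}, which yields a positive current. We smooth this current by a method modelled on Demailly's \cite{demailly}, using a Thom form of Mathai-Quillen type \cite{mq}. We then extract a curve by the ball packing argument behind the Weyl law in \cite{hutchings}, differentiated in the manner of \cite{irie}.

\subsection*{The rest of the paper}

Convexity is used only in \S\ref{sec:orbits}, where we study Reeb orbits of low index. In \S\ref{sec:break} we prove Theorem~\ref{thm:bound}. In \S\ref{sec:current} we construct the current, and in \S\ref{sec:smoothing} we turn it into a symplectic form on $W_0$. In \S\ref{sec:fillings} we obtain a curve from this form and prove Theorem~\ref{thm:obstruction}.

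\section{Reeb orbits of low index}
\label{sec:orbits}

The quaternionic trivialization of the contact structure on $\partial K$ (see \cite[\S4.1]{ch}) is invariant under $-1$. It descends to a trivialization $\tau$ of $\xi$, which is unique up to homotopy because $H^1(Y;\mathbb Z)=0$. For a closed Reeb orbit $\gamma$ in $Y$, let $\rho(\gamma)$ be the rotation number of the linearized flow with respect to $\tau$, counted in full turns. The Conley-Zehnder index is $\op{CZ}=\lfloor\rho\rfloor+\lceil\rho\rceil$.

\begin{lemma}
\label{lem:hopf}
Every closed Reeb orbit $\gamma$ in $Y$ has period at least $\frac12c_{\op{EHZ}}(K)$ and satisfies $\rho(\gamma)>1/2$. If $\rho(\gamma)<1$, then $\gamma$ is simple and transversely isotopic to the image of a Hopf circle.
\end{lemma}

\begin{proof}
Closed orbits in $\partial K$ have $\rho>1$ by \cite{hwz}. The double of $\gamma$ lifts to $\partial K$, which gives the first assertion.

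Suppose that $\rho(\gamma)<1$. Then $\gamma$ is simple and noncontractible, so it lifts to a trajectory with $z(t+T)=-z(t)$, where $T$ is its period. We claim that
\begin{equation}
\label{eqn:nochord}
\omega_0(z(t_1),z(t_2))\neq0\qquad\text{if }0<t_2-t_1<T.
\end{equation}
If not, some Lagrangian plane $L$ contains both $z(t_1)$ and $z(t_2)$. Consider the linearized flow of the $2$-homogeneous Hamiltonian defining $K$. By homogeneity $z(t)$ is a solution. Together with a nonzero solution in the contact planes, it spans a Lagrangian plane $\Lambda(t)$. The vectors $z$, $R$ and the frame $\tau$ trivialize $\R^4$ symplectically over the simply connected space $\partial K$. Hence the Maslov index of $\Lambda$ on $[0,nT]$ is $2n\rho(\gamma)+O(1)$. All crossings of $\Lambda$ with $L$ are positive, since the Hessian of the Hamiltonian is positive definite. There are crossings at all times in $\{t_1,t_2\}+T\mathbb Z$. Thus $\rho(\gamma)\ge1$, a contradiction.

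The Lagrangian planes $\op{span}(z,\mathbf jz)$, with $\mathbf j$ the quaternion, define a Legendrian fibration $Y\to S^2$. It identifies $Y$ with the space of cooriented contact elements of $S^2$. The projection of $\gamma$ is immersed because $\gamma$ is transverse, and it is injective by \eqref{eqn:nochord}. The same holds for a Hopf circle. Any two oriented embedded circles in $S^2$ are isotopic, and the positively transverse lifts of a given circle form a contractible space. The lemma follows.
\end{proof}

\begin{lemma}
\label{lem:adjunction}
Let $J$ be $\lambda$-admissible, and let $C$ be a simple curve with one puncture, at an orbit with $\op{CZ}=1$. Then $|C\cdot E|\le1$.
\end{lemma}

\begin{proof}
The relative Chern number $c_\tau$ vanishes, because $c_1(W)=0$ and $Y$ is a rational homology sphere. The orbit is simple, so the relative adjunction formula \cite{hindex} gives
\[
Q_\tau(C)=2g-1+2\delta\ge-1,
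\]
where $g$ is the genus and $\delta\ge0$ counts singularities. Since $E\cdot E=-2$, we have $Q_\tau(C)=q-\frac12(C\cdot E)^2$, where $q$ depends only on the $\tau$-framed knot. By Lemma~\ref{lem:hopf} we can compute $q$ from a fiber of $W\to E$, which gives $q=-1/2$.
\end{proof}

\section{Breaking holomorphic curves}
\label{sec:break}

In this section we reduce Theorem~\ref{thm:bound} to Lemma~\ref{lem:adjunction}. The reduction will be needed again later, so we state it more generally.

\begin{proposition}
\label{prop:break}
Suppose that all closed orbits of $\lambda'$ have $\op{CZ}\ge1$, and let $J$ be generic and $\lambda'$-admissible. Suppose some curve satisfies $\A(C)\le r|C\cdot E|$. Then this inequality also holds for a simple immersed curve with one puncture, at an orbit with $\op{CZ}=1$.
\end{proposition}

\subsection{Preliminaries on moduli spaces}

There are no closed curves for generic $J$. Indeed by adjunction a simple closed curve is a sphere in the class $\pm E$, and this has index $-2$.

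Let $\M$ be the moduli space of simple curves with given genus $g$, asymptotic orbits $\gamma_1,\ldots,\gamma_n$, and relative homology class, where $C\cdot E\neq0$. We order the punctures and give them asymptotic markers. Then $\M$ is a manifold of dimension
\begin{equation}
\label{eqn:index}
\op{ind}=2g-2+\sum_i(\op{CZ}(\gamma_i)+1).
\end{equation}

We recall the following from \cite[\S3]{wendl}. Let $u\in\M$, let $z_j$ be the zeros of $du$, let $k_j$ be their orders, and put $Z=\sum k_j$. The normal bundle $N$ extends over the $z_j$ and carries a Cauchy-Riemann operator $D^N$ of index $\op{ind}-2Z$. Since $u$ is regular, $D^N$ is surjective, and normal projection $T_u\M\to\ker D^N$ is onto. The kernel of this projection has dimension $2Z$. It consists of the variations $du(w)$, where the vector field $w$ has a pole of order at most $k_j$ at each $z_j$.

Let $\op{II}$ be the normal component of $\nabla du$. It is complex bilinear up to $O(|du|^2)$. Call $z_j$ an {\bf ordinary cusp} if $k_j=1$ and, in a coordinate $z$ centered at $z_j$, we have $\op{II}(\partial_z,\partial_z)=c_jz+O(|z|^2)$ with $c_j\neq0$.

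Near the first puncture, $u$ is a graph over the orbit cylinder of the form $e^{\mu s}(e(t)+o(1))$. Here $\mu$ is the slowest decay rate allowed by the asymptotic operator, and $e$ is a possibly zero element of the corresponding eigenspace. Applying a fixed nonzero linear functional to $e$ gives a smooth function
\[
F:\M\longrightarrow\R;
\]
compare \cite[\S3]{ht}. The same recipe defines $F(v)$ for any decaying solution of $D^Nv=0$ near this puncture. The derivative $dF$ is normal projection followed by this linear functional.

\subsection{The function $F$ has no maximum}

\begin{lemma}
\label{lem:cusps}
For generic $J$, if $u$ is a critical point of $F$, then all zeros of $du$ are ordinary cusps.
\end{lemma}

\begin{proof}
By transversality for holomorphic jets \cite{barraud,zehmisch}, prescribing the orders $k_j$ defines a submanifold of codimension $\sum(4k_j-2)$ in the universal moduli space. Requiring a zero of order one not to be ordinary adds $2$ to the codimension. So the curves to be excluded lie in countably many strata, each of codimension greater than $2Z$. Over the regular curves in such a stratum, $\ker D^N$ is a vector bundle of rank $\op{ind}-2Z$, and $F$ defines a section of its dual. By the Sard-Smale theorem it is enough to show that this section is transverse to zero.

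Suppose $F$ vanishes on $\ker D^N$. For a compactly supported section $\beta$, set $\Lambda(\beta)=F(v)$, where $D^Nv=\beta$. This is well defined. It annihilates $D^Nv$ for compactly supported $v$, so it solves the adjoint equation. It is nonzero, as one sees by cutting off a solution near the puncture with $F(v)\neq0$. By unique continuation, $\Lambda$ does not vanish on any open set.

Now vary $J$ near an embedded piece of the curve, keeping it fixed along the curve. This changes $D^N$ by an arbitrary antilinear bundle map $B$ supported in that piece \cite[\S6]{super}. It changes our section by $v\mapsto-\Lambda(Bv)$. A nonzero $v\in\ker D^N$ has isolated zeros, so $\Lambda(Bv)\neq0$ for some $B$. Hence these variations span $(\ker D^N)^*$.
\end{proof}

\begin{lemma}
\label{lem:nomax}
Unless $n=1$ and $\op{CZ}(\gamma_1)=1$, the function $F$ has no local maximum.
\end{lemma}

\begin{proof}
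Suppose $u$ is a local maximum. Then $F=0$ on $\ker D^N$, and all the $z_j$ are ordinary cusps. Let $V$ be the space of decaying solutions of $D^Nv=0$ with at most simple poles at the $z_j$.

{\em Step 1.} We show that $F|_V\neq0$. The space $V$ is the kernel of a Cauchy-Riemann operator on $N\otimes\mathcal O(\sum z_j)$, whose index is \eqref{eqn:index}. By \cite[Prop.\ 2.2]{wendl}, an operator on a line bundle is surjective if its index exceeds $2g-2$ plus the number of even punctures. Here this condition reads
\[
\sum_i\lceil\op{CZ}(\gamma_i)/2\rceil>0,
\]
and it holds. Now impose decay slightly faster than $e^{\mu s}$ at the first puncture. This lowers the index by the dimension of the eigenspace, and replaces the first summand by $\lfloor\op{CZ}(\gamma_1)/2\rfloor$. By hypothesis the sum is still positive. So both operators are surjective, and the leading coefficient maps $V$ onto the eigenspace.

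{\em Step 2.} We show that $F|_V=0$. Fix a cusp $z_j$ and $\alpha\in\C$. Take a path $u_\tau$ in $\M$ with initial velocity $du(w)$, where $w=(\alpha/z+O(1))\partial_z$ near $z_j$ and $w$ has no other pole. Away from the cusps, $u_\tau$ is the normal graph over $u$ of a section $v_\tau$ with $\dot v_0=0$. Therefore $v^\alpha=\ddot v_0$ solves $D^Nv^\alpha=0$, and $F(v^\alpha)$ is the second derivative of $F(u_\tau)$. In particular $F(v^\alpha)\le0$.

The reparametrization which puts $u_\tau$ in graph form has initial velocity $-w$. Differentiating twice gives
\[
v^\alpha=(\ddot u_0)^N-\op{II}(w,w)=-c_j\alpha^2z^{-1}+O(1)
\]
near $z_j$, while $v^\alpha$ is bounded near the other cusps. Thus $v^\alpha+v^{i\alpha}\in\ker D^N$, so $F(v^\alpha)+F(v^{i\alpha})=0$, and both terms vanish. The sections $v^\alpha$ realize all residues. Together with $\ker D^N$ they span $V$, and this contradicts Step 1.
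\end{proof}

\subsection{The action bound}
\label{sec:proofbound}

\begin{proof}[Proof of Proposition~\ref{prop:break}.]
Among curves with $\A(C)\le r|C\cdot E|$, consider those of least action, and among these choose one of largest Euler characteristic. It is simple, since otherwise the underlying simple curve would have smaller action. Let $\M$ be its moduli space.

We claim that $\M$ is compact. By \cite{behwz}, a sequence in $\M$ has a subsequence converging to a building. The main level has the same intersection number with $E$, and its total action is at most $\A(C)$. So one of its components covers a simple curve which satisfies our inequality. By minimality of the action, that component is simple, it is the only nonconstant one, and the upper levels consist of covers of orbit cylinders and constants. If there were any node, constant component, or upper level, then by stability this component would have larger Euler characteristic than $C$. So the limit lies in $\M$.

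Hence $F$ attains a maximum, and Lemma~\ref{lem:nomax} gives $n=1$ and $\op{CZ}(\gamma_1)=1$. Curves which are not immersed have codimension at least two in $\M$, so we may choose an immersed one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}.]
If the inequality fails, then by Proposition~\ref{prop:break} it fails for a curve as in Lemma~\ref{lem:adjunction}. Such a curve has $|C\cdot E|\le1$, and its action is at least $\frac12c_{\op{EHZ}}(K)$ by Lemma~\ref{lem:hopf}.
\end{proof}

\section{The obstructing current}
\label{sec:current}

For the rest of the paper we assume that $B(a)$ does not embed in $X=\op{int}(K)$. Our first task is to produce a positive current on $X$. Everything on $X$ is chosen invariant under $-1$.

\subsection{An adapted almost complex structure}
\label{sec:J}

Let $\varphi(s)=1-e^{-s}$. Identify the end of $X$ with $[1,\infty)\times\partial K$ by $(s,y)\mapsto\sqrt{\varphi(s)}\,y$, so that $\lambda_0=\varphi\lambda$ there. Fix a metric on $X$ which is a product on the end. Let $B_j$ be the Euclidean ball of radius $jr_0$ about the origin, for a small fixed $r_0$.

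Choose a function $\psi$ on $X$ with positive radial derivative away from $0$. We take it to equal $|z|^2/4$ on $B_5$, and to be a function of $s$ with $\psi'=\varphi$ on the end. Let $J_\infty$ send the Liouville vector field $z/2$ to the Hamiltonian vector field of $\psi$, and let it be compatible with $\omega_0$ on $\ker d\psi\cap\ker\lambda_0$. We can arrange that $J_\infty=i$ on $B_5$, and that $J_\infty$ is $s$-invariant on the end, where $J_\infty\partial_s=R$. By construction,
\begin{equation}
\label{eqn:10}
d\psi+i\lambda_0\quad\text{has type $(1,0)$ for $J_\infty$.}
\end{equation}

Over $X\setminus\{0\}$, choose a complex trivialization $P:\C\to\ker d\psi\cap\ker\lambda_0$ which on the end is $s$-invariant and symplectic for $d\lambda$. There we can write $\mathcal L_RP=PB$, with $B$ a traceless real $2\times2$ matrix.

For a large number $\kappa$, define $J$ on $\{s\ge2\}$ by
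\begin{equation}
\label{eqn:J}
J\partial_s=fR,\qquad JP=fP(i+B/\kappa),\qquad f=\det(i+B/\kappa)^{-1/2}.
\end{equation}
Extend $J$ so that it equals $J_\infty$ off the end, with $J-J_\infty=O(1/\kappa)$ in $C^1$. We call $\op{span}(\partial_s,R)$ the {\bf trivial line}. The form $\omega_0$ tames $J$. For a unit $J$-complex line $\Pi$ on the end we have, uniformly in $\kappa$,
\begin{equation}
\label{eqn:tame}
\omega_0(\Pi)\ge c\left(e^{-s}+\op{dist}(\Pi,\text{trivial line})^2\right).
\end{equation}

The reason for \eqref{eqn:J} is that over every Reeb trajectory, closed or not, the normal vector fields $P(e^{\kappa(s+it)}v)$ solve the linearized Cauchy-Riemann equation exactly. This will let us smooth a current along an arbitrarily long cylinder without accumulating errors.

\subsection{Duality}

By a {\bf positive current} we mean integration of $2$-forms against a locally finite positive measure on the bundle of $J$-complex lines. Write $d^c=-d(\cdot)\circ J$ and $\ell=\frac1{2\pi}\log|z|$.

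\begin{lemma}
\label{lem:current}
There is a closed positive current $T$ on $X$, invariant under $-1$, with Lelong number $1$ at the origin and $T(\omega_0)\le a$.
\end{lemma}

\begin{proof}
Let $\hat X$ be the complex blowup at the origin, with exceptional curve $e$. Let $\chi$ be a cutoff function supported in $B_1$ and equal to $1$ near $0$. The form $\omega_0+a\,dd^c(\chi\ell)$ extends to a smooth closed form $\hat\omega$ on $\hat X$ with area $a$ on $e$.

There is no compactly supported $\beta$ such that $\hat\omega+d\beta$ tames $J$. Otherwise, linear interpolation from a small blowup form would give a compactly supported deformation of symplectic forms, all positive on $e$. Blowing down and applying Moser's argument would then embed $B(a)$ in $X$; see \cite{mp,mcduff}.

By the Hahn-Banach theorem, each compact set $\{s\le n\}$ therefore carries a nonzero positive current $T_n$, closed in the interior, with $T_n(\hat\omega)\le0$. Outside $B_1$ we have $\hat\omega=\omega_0$. So $T_n$ has positive mass over $\overline{B_1}$, and if we normalize this mass to $1$, then the $\omega_0$-mass of $T_n$ outside $B_1$ is bounded. A subsequence converges to a nonzero closed positive current $\hat T$, and $\hat T(\hat\omega)\le0$ by Fatou's lemma.

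Near $e$ the structure is integrable, so the part of $\hat T$ on $e$ is $k[e]$ with $k\ge0$. Let $T$ be the pushforward of $\hat T$ to $X$, and let $m$ be its Lelong number at $0$. The Lelong-Jensen formula gives
\[
\hat T(\hat\omega)=T(\omega_0)-am+ak.
\]
Hence $T\neq0$ and $0<T(\omega_0)\le am$. Divide by $m$ and average over $\pm1$.
\end{proof}

\begin{lemma}
\label{lem:limit}
The mass of $T$ in any ball of radius $r\le1$ is at most $Cr^2$, with $C$ independent of $\kappa$. There are $s_n\to\infty$ such that the translates of $T$ by $-s_n$ converge to $(\partial_s\wedge R)\,ds\otimes\nu$. Here $\nu$ is the lift of an $R$-invariant measure on $Y$ of mass at most $a/2$.
\end{lemma}

\begin{proof}
Let $\chi(s)$ increase from $0$ to $1$ on a unit interval. Since $T$ is closed,
\[
T(\chi'\varphi\,ds\wedge\lambda)=T((1-\chi)\omega_0)\le a.
\]
Also $T(d\lambda)$ is finite on the end. So $T$ has uniformly bounded mass in unit balls, and the first assertion is the monotonicity formula. A limit of translates is annihilated by $d\lambda$, so it is tangent to the trivial lines. Being closed, it is given by a measure invariant under $\partial_s$ and $R$. The displayed inequality bounds the mass on $\partial K$ by $a$.
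\end{proof}

\section{Smoothing the current}
\label{sec:smoothing}

Fix a small $\epsilon>0$. In this section we replace $T$ by a symplectic form on $W_0$ with an explicit boundary value.

\subsection{Fluxes}

\begin{definition}
A {\bf flux} is a closed $2$-form $\sigma$ on $Y$ with $\lambda\wedge\sigma>0$. It is {\bf filled} if it is the boundary value of a positively oriented symplectic form on $W_0$ for which $E$ is symplectic of area $1-\epsilon$. Two fluxes $\sigma,\sigma'$ are {\bf close} if $\sigma'-\sigma=db$, where
\[
|b\wedge\sigma''|\le\epsilon\,\lambda\wedge\sigma''\qquad\text{for }\sigma''=\sigma,\ \sigma',\ d\lambda.
\]
\end{definition}

\begin{lemma}
\label{lem:close}
If $\sigma$ is filled and $\sigma'$ is close to $\sigma$, then $\sigma'+2\epsilon\,d\lambda$ is filled.
\end{lemma}

\begin{proof}
The form $\sigma+d(s(b+2\epsilon\lambda))$ is symplectic on $[0,1]\times Y$. Glue this collar to the filling using the coisotropic neighborhood theorem.
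\end{proof}

We now describe the fluxes that will arise. Put $G(y,\zeta)=\exp_y(P\zeta)$ for $(y,\zeta)\in Y\times\C$, and let $\partial_\theta$ generate rotation of $\C$. Given an $R$-invariant measure $\nu$, a function $k$ on $Y$, and a smooth radial probability density $g$ supported in a small disk, define
\[
S(\nu,k,g)=G_*\big((R+k\partial_\theta)\,\nu\otimes g\big).
\]
This is a closed $1$-current, which we regard as a $2$-form. It is smooth, because locally $\nu$ is the product of $dt$ and a transverse measure. At $x\in Y$ it is dual to the vector $\int V\,dm_x$. Here $V=R(x)+O(|\zeta|)$ is the image of $R+k\partial_\theta$. Up to a bounded factor, $m_x$ is $g(\zeta)$ times the transverse measure on the disk $G^{-1}(x)$.

We need two variation formulas. If the points $G(y,\zeta)$ move with velocity $w$, then $S$ changes at the rate $db$, where $b(V')=\pm\int\det(w,V,V')\,dm_x$. Thus
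\begin{equation}
\label{eqn:move}
|b(V')|\le C\int|w|\,|V-V'|\,dm_x.
\end{equation}
Next, $g\partial_\theta$ is the boundary of a $2$-current on $\C$ with the same radius of support and with density at most $1/2\pi$. So changing $k$ to $k'$ changes $S$ by $db$ with
\begin{equation}
\label{eqn:twist}
|b(x)|\le C\sup|k'-k|\cdot(\text{transverse mass}),
\end{equation}
where the supremum and the mass are taken over the orbits contributing at $x$.

Write $g_\delta=\delta^{-2}g(\cdot/\delta)$. The goal of this section is the following.

\begin{proposition}
\label{prop:filled}
If $\kappa$ is sufficiently large, then there are an $R$-invariant measure $\nu$ of mass at most $a/2$, and a density $g$ supported in the unit disk, such that $S(\nu,\kappa,g_\delta)+6\epsilon\,d\lambda$ is filled for all small $\delta>0$.
\end{proposition}

In the proof, $T$, $\nu$ and $s_n$ are as in \S\ref{sec:current}. The constants $C,c>0$ do not depend on $\kappa$, while $C_\kappa$ may.

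\subsection{The smoothing operator}

Fix $\delta$ small and $n$ large. On $\{s\le s_n+1\}$ we smooth at the scale
\[
\delta(x)=\delta\,e^{\kappa(\psi(x)-\psi(s_n))}.
\]

We first prepare $T$ near the origin. Let $\delta_1$ be the value of $\delta(x)$ on $\partial B_4$. Choose a smooth bump distribution of width $\delta_1$ on the complex linear maps near the identity, and cut these maps off in $B_5\setminus B_4$. Let $T_1$ be the average of the pushforwards of $T$. Then $T_1$ is closed and satisfies the mass bound of Lemma~\ref{lem:limit}. It is positive except near $B_5\setminus B_4$, where its planes are within $C\delta_1\le C\delta(x)$ of complex lines. On a neighborhood of $B_3$ it is smooth away from $0$, and its Lelong number at $0$ is still $1$. Its density near $B_3\setminus B_1$ is at most $C\delta_1^{-2}$.

On $X\times\C^2$, with fiber coordinate $v$, put $t=|v|^2/2$ and $\vartheta=\kappa\lambda_0$. Let $\omega_v$ be the standard form on $\C^2$ minus $dt\wedge\vartheta$. It annihilates the {\bf horizontal lifts} $(w,i\vartheta(w)v)$, and $d\omega_v=dt\wedge d\vartheta$. Let $p(t)$ be the multiple of $(1+t)^{-10}$ for which $\int_{\C^2}p''=1$. Since $dt\wedge\omega_v^2=0$, the form
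\[
U=\tfrac12p''\omega_v^2-p'\omega_v\wedge d\vartheta+p\,d\vartheta^2
\]
is closed. So $T_1\wedge U$ is a closed $2$-current. Over a plane $\Pi$ of $T_1$ it consists of two terms:
\begin{itemize}
\item the horizontal lift of $\Pi$, with weight $p''$;
\item the Poisson bivector of the fiber, with weight $\kappa\,\omega_0(\Pi)|p'|$.
\end{itemize}

Let $X_1$ be a positive multiple of the radial vector field, equal to $\partial_s$ on the end. Multiply $X_1$ and $P$ by a cutoff function which vanishes on $B_1$ and equals $1$ outside $B_2$. Let $h$ be a radial diffeomorphism from $\C$ onto a disk of radius $2r_\kappa$, with $r_\kappa$ small. We take $h$ to be the identity for $|\zeta|\le r_\kappa$, and to satisfy $\log|\zeta|=1/(2r_\kappa-|h(\zeta)|)$ near infinity. Define $\Phi:X\times\C^2\to X$ as follows. Put $\zeta=\delta(x)v$ and $h(\zeta_1)=\alpha+i\beta$, let $x'$ be the image of $x$ under the time one flow of $\alpha X_1+\beta J_\infty X_1$, and set
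\begin{equation}
\label{eqn:Phi}
\Phi(x,v)=\exp_{x'}\big(P\,h(e^{\kappa(\alpha+i\beta)}\zeta_2)\big).
\end{equation}

The pushforward $\Phi_*(T_1\wedge U)$ is closed and equals $T_1$ on $B_1$. It is smooth away from $0$. Near $B_2$ this holds because $T_1$ is smooth. Elsewhere it holds because $\Phi(x,\cdot)$ is a diffeomorphism onto a small bidisk, and the resulting kernel is flat at the boundary of the bidisk. Finally let
\[
\Omega=\Phi_*(T_1\wedge U)+\epsilon\omega_0+\epsilon\,d(\chi(s)e^{s-s_n}\lambda),
\]
where $\chi$ increases from $0$ to $1$ on $[2,3]$.

\begin{lemma}
\label{lem:tames}
If $\kappa$ is large, and then $\delta$ is small, then for all large $n$ the form $\Omega$ tames $J$ on $\{s\le s_n\}\setminus\{0\}$.
\end{lemma}

\begin{proof}
A bivector, regarded as a $2$-form, is evaluated on a complex line $\Pi'$ by wedging with $\Pi'$. If a unit plane $\Pi$ is within distance $D$ of some complex line, then
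\begin{equation}
\label{eqn:wedge}
\Pi\wedge\Pi'\ge-CD^2.
\end{equation}
Indeed the left side is the Jacobian of the projection of $\Pi$ to $TX/\Pi'$. This is the squared norm of the linear part minus that of the antilinear part.

The region $|\zeta|\ge r_\kappa/2$ contributes at most $C_\kappa\delta(x)^2$, by the decay of $p$. So assume $|\zeta|\le r_\kappa/2$.

{\em Step 1.} Let $\Pi$ be a complex line. We claim that the image of its horizontal lift is within distance $D$ of a complex line, where
\begin{equation}
\label{eqn:defect}
D^2\le C\,\omega_0(\Pi)|\zeta|^2+C_\kappa|\zeta|^4.
\end{equation}
Let $\mathbf P:\C^2\to TX$ be the $J_\infty$-linear map given by $X_1$ and $P$. The horizontal lift of $w$ is sent to
\[
w+(\nabla_w\mathbf P)\zeta+\kappa\,\mathbf P\big((d\psi+i\lambda_0)(w)\,\zeta\big)+O(C_\kappa|\zeta|^2).
\]
By \eqref{eqn:10} the third term is $J_\infty$-linear in $w$. Since $J-J_\infty=O(1/\kappa)$ in $C^1$, the $J$-antilinear part of the whole expression is, to first order in $\zeta$, an endomorphism of norm at most $C|\zeta|$. Only its component from $\Pi$ to $TX/\Pi$ contributes to $D$ at first order. This proves \eqref{eqn:defect} on $\{s\le2\}$.

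On $\{s\ge2\}$, first let $\Pi$ be the trivial line. Then $\zeta_1$ does not contribute to that component. By \eqref{eqn:J}, the contribution of $\zeta_2$ is a bounded multiple of
\[
\kappa\varphi\,JP\zeta_2-fP(\kappa\varphi\,i+B)\zeta_2=f(\varphi-1)PB\zeta_2=O(e^{-s}|\zeta|).
\]
For general $\Pi$, the component differs from this by at most $C|\zeta|$ times the distance to the trivial line. Now \eqref{eqn:defect} follows from \eqref{eqn:tame}. For the planes of $T_1$ near $B_5\setminus B_4$, we must add $C\delta(x)^2$ to the right side.

{\em Step 2.} Suppose $x\notin B_2$. Then the image of the Poisson bivector has wedge product at least $c\,\delta(x)^2$ with every unit complex line. We also have $(1+t)p''=11|p'|$. So for large $\kappa$, the two terms of $T_1\wedge U$ together contribute at least
\[
\omega_0(\Pi)\delta(x)^2\big(c\kappa|p'|-C(1+t)p''\big)-C_\kappa p''|\zeta|^4\ \ge\ -C_\kappa p''|\zeta|^4.
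\]
The pushforward of Lebesgue measure in $v$ has density $O(\delta(x)^{-4})$. By the mass bound in Lemma~\ref{lem:limit}, the total at any point is at least $-C_\kappa\delta(x)^2$. On the end, $\delta(x)^2\le\delta^2e^{s-s_n}$. So for small $\delta$ this error is dominated by the last two terms of $\Omega$.

{\em Step 3.} For $x\in B_2\setminus B_1$ we use the density bound for $T_1$ instead. The fiber term is nonnegative up to terms of higher order in $\delta(x)$. The horizontal term contributes at least $-C\delta(x)^2\delta_1^{-2}\ge-Ce^{-c\kappa}$, again up to higher order terms. For large $\kappa$ this is dominated by $\frac12\epsilon\omega_0$.
\end{proof}

\subsection{The boundary value}

\begin{proof}[Proof of Proposition~\ref{prop:filled}.]
{\em Step 1.} On $B_1$ we have $\Omega=dd^cu$, where $u$ is even, strictly plurisubharmonic, smooth away from $0$, and bounded above by $\ell$ plus a constant. Replace $u$ by its regularized maximum with
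\[
(1-\epsilon)\ell+|z|^4-\text{const},
\]
for a large constant. This does not change $u$ near $\partial B_1$, and it gives the displayed function near $0$. The new form descends to the quotient and extends as a K\"ahler form over $E$, which has area $1-\epsilon$. So the restriction of $\Omega$ to $\{s=s_n\}$ bounds a filling.

{\em Step 2.} Let $n\to\infty$ with $\delta$ fixed. By Lemma~\ref{lem:limit}, the boundary values converge smoothly. For the limiting current the fiber term vanishes, and the horizontal lifts are the surfaces $(s,\gamma(t),e^{i\kappa t}v)$ over Reeb trajectories $\gamma$. By \eqref{eqn:Phi}, the coordinate $v_1$ only reparametrizes their images. So the limit is
\[
S(\nu,\kappa,\tilde g)+2\epsilon\,d\lambda,
\]
where $\tilde g$ is the image under $v\mapsto h(\delta v)$ of the probability density proportional to $(1+|v|^2/2)^{-11}$. This is a flux because $r_\kappa$ is small. By Lemma~\ref{lem:close}, $S(\nu,\kappa,\tilde g)+4\epsilon\,d\lambda$ is filled.

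{\em Step 3.} It remains to remove the tail of $\tilde g$. For large $M$, choose a radial probability density $g$ which is supported in $|v|\le2M$ and agrees with the above density on $|v|\le M$. Then $\tilde g-g_\delta$ is the divergence of a radial vector field supported in the tail $|\zeta|\ge M\delta$. Its length is at most $C|\zeta|\tilde g+C_\kappa\delta^{20}$, and the last term is negligible. So \eqref{eqn:move} applies with $|w|\le C|\zeta|$ on the tail. Put
\[
I_x=\int_{|\zeta|\ge M\delta}|\zeta|^2\,dm_x\le C_\kappa M^{-20}.
\]
If $|V'-R|\le C_\kappa M\delta$, then $|b(V')|\le C_\kappa I_x$. This covers all vectors in the two fluxes except those from the tail of $\tilde g$. Those give an additional term
\[
C_\kappa\Big(\int_{|\zeta|\ge M\delta}|\zeta|\,dm_x\Big)^2\le C_\kappa I_x\int dm_x.
\]
So for large $M$ the two fluxes are close. Apply Lemma~\ref{lem:close}, and rescale $g$ and $\delta$ by the factor $2M$.
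\end{proof}

\section{From fillings to holomorphic curves}
\label{sec:fillings}

Fix $\kappa$, $\nu$ and $g$ as in Proposition~\ref{prop:filled}. We may assume that $\kappa>\sup|B|$, and that $\kappa/2\pi$ times each period is irrational. We want to attach to the filling an arbitrarily long cylindrical neck of small volume. The obstacle is that $\nu$ may charge closed orbits, around which the flux twists at the rate $\kappa$. So we first make the Reeb flow twist at this rate there.

\subsection{Opening up closed orbits}

Let $\Gamma$ be a finite union of simple closed orbits, and let $d(x)$ be the distance from $x$ to $\Gamma$. Constants $C_\Gamma$ may depend on $\Gamma$ but not on $\delta$.

Near each component $\gamma$, choose coordinates $(t,\sqrt{2I}e^{i\theta})$, with normal frame $P$ along $\gamma$, such that
\[
\lambda=(1-H)\,dt+I\,d\theta,\qquad H=I\,q(t,\theta)+O(I^{3/2}).
\]
The trajectories satisfy $\dot\theta=H_I$ and $\dot I=-H_\theta$. Since all iterates of $\gamma$ are nondegenerate, monomials of odd degree are nonresonant. By the Birkhoff normal form and Borel's lemma, we may assume that the Taylor series of $H$ in the normal variables is even. Then $H$ is a smooth function of $(t,I,\theta)$ up to $I=0$, and we extend it smoothly to $I<0$.

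\begin{lemma}
\label{lem:open}
For small $\delta$ there are a nondegenerate contact form $\lambda'$, with Reeb vector field $R'$, and a diffeomorphism $\Psi$ from $Y\setminus\Gamma$ onto the complement of the closed tubes of radius $2\delta$, such that:
\begin{itemize}
\item[\emph{(a)}] $|\nabla^j(\lambda'-\lambda)|\le C_\Gamma\delta^2/(\delta+d)^j$ for $j\le3$, and $\Psi$ moves points by at most $C_\Gamma\delta^2/(\delta+d)$.
\item[\emph{(b)}] $\Psi_*R=(1+O(\delta^2))R'$.
\item[\emph{(c)}] On the tubes of radius $\delta$, the field $R'$ is a constant multiple of $\partial_t+\kappa\partial_\theta$.
\item[\emph{(d)}] Every closed orbit $\gamma'$ of $\lambda'$ has $\rho>1/2$. If $\rho(\gamma')<1$, then $(\lambda',\gamma')$ can be deformed, through contact forms with transverse knots, to $(\lambda,\gamma'')$ for a simple Reeb orbit $\gamma''$ of $\lambda$. The ratio of the two periods is $1+O(\delta^2)$.
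\end{itemize}
\end{lemma}

\begin{proof}
Put $I_0=2\delta^2$. Let $\Psi$ replace $I$ by $I+I_0\chi(I)$, for a fixed cutoff function $\chi$ equal to $1$ near $0$. As $Y$ is a rational homology sphere, there is a closed $1$-form $\alpha$ on $Y\setminus\Gamma$ which equals $d\theta+c_\gamma dt$ near each $\gamma$. Outside the tubes, let $\lambda'=\Psi_*(\lambda+I_0\alpha)$. With $x=I-I_0$, near the tubes this reads
\[
\lambda'=(1+c_\gamma I_0-H')\,dt+I\,d\theta,\qquad H'=H(t,x,\theta).
\]
For $x<0$ use the same formula with
\[
H'=(1-\beta(u))H(t,x,\theta)+\beta(u)\kappa x,\qquad u=\log(|x|/I_0).
\]
Here $\beta$ is nondecreasing and independent of $\delta$. It vanishes near $-\infty$ and equals $1$ for $u\ge-\log2$. Assertions (a), (b), (c) follow from these formulas.

The orbits outside the tubes are images of orbits of $\lambda$, with the same rotation numbers. Inside a tube write $H'=x\tilde q$, so that
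\[
\dot u=-\tilde q_\theta,\qquad\dot\theta=\tilde q+\tilde q_u\ge q-O(\delta^2).
\]
Consider an orbit which closes after $k$ turns along $\gamma$. By comparison with the circle flow $\dot\theta=q$, it winds around $\gamma$ at least $k(\rho(\gamma)-o(1))$ times. The linearized equation in the coordinates $(u,\theta)$ has bounded coefficients, and $\partial\dot\theta/\partial u=O(|\beta'|+|\beta''|+\delta^2)$. So if $\beta$ varies slowly, a tangent vector needs a very long time to turn past the direction $\pm\partial_u$. Hence the rotation number differs from the winding number by an arbitrarily small multiple of $k$. Since $\rho(\gamma)>1/2$, we can fix $\beta$ so that all these orbits have $\rho>k/2$. The same bound is immediate on the core and on the torus $x=0$.

Thus $\rho<1$ forces $k=1$, and then the orbit is $C^1$ close to $\gamma$. Linear interpolation of the forms and the knots now proves (d).

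Finally, any degenerate orbit meets the open set $\{I_0/4<I<I_0\}$. A small perturbation there, flat at its boundary, makes $\lambda'$ nondegenerate and preserves the above estimates.
\end{proof}

\subsection{Long necks}

From now on, constants $C$ depend only on $K$ and $a$.

\begin{lemma}
\label{lem:neck}
For suitable $\Gamma$ and all small $\delta$, there are fluxes $\sigma_\pm$, and cylindrical almost complex structures $J_\pm$ for $\lambda'$, such that:
\begin{itemize}
\item[\emph{(a)}] $\sigma_-$ is filled, and $\int_Y\lambda'\wedge\sigma_-\le a/2+C\epsilon$.
\item[\emph{(b)}] $\sigma_+-\sigma_-=db$ with $|b|\le C\epsilon^2$, and $\int_Y|\sigma_\pm|\le C$.
\item[\emph{(c)}] For every $L\ge2$ there is a symplectic form $\Theta$ on $[0,2L+1]\times Y$ with boundary values $\sigma_-$ and $\sigma_+$, which is independent of $L$ near the boundary. It tames $J_-$ on $[0,L]$ and $J_+$ on $[L+1,2L+1]$. In between it tames a fixed interpolation which preserves $\ker\lambda'$ and sends $\partial_s$ to $R'$.
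\end{itemize}
\end{lemma}

\begin{proof}
{\em Step 1.} Given $\eta>0$, let $\Gamma$ consist of the finitely many closed orbits on which the transverse measure of $\nu$ has an atom of mass at least $\eta$. Let $\nu_*$ be the restriction of $\nu$ to $Y\setminus\Gamma$, and let $\eta_\delta(x)$ be its transverse mass within distance $10\delta$ of $x$. All errors coming from $\nu_*$ will be bounded by an expression
\[
e(x)=\eta_\delta(x)\Big(C_0+C_\Gamma\frac{\delta}{\delta+d(x)}\Big),
\]
where $C_0$ depends on $\kappa$ and $g$ but not on $\Gamma$. Now $\eta_\delta(x)\to0$ as $\delta$ and $d(x)$ tend to $0$, and $\limsup_{\delta\to0}\sup\eta_\delta\le\eta$. Therefore $\limsup_{\delta\to0}\sup e\le C_0\eta$. We choose $\eta$ so that $e<\epsilon^2/10$ for small $\delta$.

Project $P$ to $\ker\lambda'$ and rescale it to a symplectic frame $P'$. Write $\mathcal L_{R'}P'=P'B'$, and let $S'$ be the analogue of $S$ for $R'$ and $P'$. Since $B'$ is traceless, the equation $\det(B'+ki)=1$ has two smooth solutions $k_-<k_+$. Define
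\begin{equation}
\label{eqn:Jpm}
J_\pm\partial_s=R',\qquad J_\pm P'=\pm P'(B'+k_\pm i).
\end{equation}
Both are tamed by $d\lambda'$ on $\ker\lambda'$.

{\em Step 2.} By Lemma~\ref{lem:open}(b), $\Psi$ carries the transverse measure of $\nu_*$ to that of an $R'$-invariant measure $\nu'$. Let $\tau_\Gamma$ be the form $S(\nu|_\Gamma,\kappa,g_\delta)$, computed with the tubular coordinates in place of $G$. By Lemma~\ref{lem:open}(c), it is a nonnegative function times $d\lambda'$. We compare
\[
S(\nu,\kappa,g_\delta)+6\epsilon\,d\lambda\qquad\text{and}\qquad S'(\nu',k_-,g_\delta)+\tau_\Gamma+6\epsilon\,d\lambda'.
\]
All vectors $V$ in these fluxes, and in the straight line homotopies between the smoothing maps, are within $C_\Gamma\delta$ of $R$.

For $\nu|_\Gamma$ the points move by $O(\delta^2)$, so \eqref{eqn:move} gives an error $O(\delta)$. For $\nu_*$ they move by at most $C_\Gamma\delta^2/(\delta+d)$, so \eqref{eqn:move} gives an error at most $e(x)$. Changing the twisting to $k_-$ costs at most $e(x)$ by \eqref{eqn:twist}. Finally $\lambda'-\lambda=O(\delta^2)$. So the two fluxes are close, with $\lambda'$ in place of $\lambda$. By Lemma~\ref{lem:close},
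\[
\sigma_-=S'(\nu',k_-,g_\delta)+\tau_\Gamma+8\epsilon\,d\lambda'
\]
is filled. Since $\nu$ has mass at most $a/2$, this proves (a). Put
\[
\sigma_+=S'(\nu',k_+,g_\delta)+\tau_\Gamma+(8\epsilon+\epsilon^2)\,d\lambda'.
\]
Then (b) follows from \eqref{eqn:twist}.

{\em Step 3.} Let $(\delta(s),k_s)$ equal $(\delta e^{-s},k_-)$ on $[0,L]$ and $(\delta e^{s-2L-1},k_+)$ on $[L+1,2L+1]$, and interpolate in between. Let $\sigma_s=S'(\nu',k_s,g_{\delta(s)})$. The variation formulas give $b_s$ with $\dot\sigma_s=db_s$, so $\sigma_s+ds\wedge b_s$ is closed.

On the two long pieces, this form is the average of the surfaces obtained by displacing the cylinders over trajectories of $R'$ by a normal field $P'\zeta$. Here $\partial_s\zeta=\pm\zeta$ and $\partial_t\zeta=ik_\pm\zeta$. By \eqref{eqn:Jpm} this field solves the linearized Cauchy-Riemann equation. By Lemma~\ref{lem:open}(a), the tangent planes are therefore within
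\[
\delta(s)^2\big(C_0+C_\Gamma\delta^2/(\delta+d)^3\big)
\]
of complex lines. Their density is at most $C_0\eta_\delta(x)\delta(s)^{-2}$. By \eqref{eqn:wedge}, on complex lines the form is bounded below by $-e(x)(\delta(s)/\delta)^2(ds\wedge\lambda'+d\lambda')$.

On $[L,L+1]$ the planes are within $O(\delta(s))$ of $\op{span}(\partial_s,R')$, and the term coming from $\dot k_s$ is bounded by \eqref{eqn:twist}. So there the form is bounded below by $-e(x)(ds\wedge\lambda'+d\lambda')$.

Choose $\phi$ increasing from $8\epsilon$ to $8\epsilon+\epsilon^2$, independent of $L$ near the ends. We can arrange that $\phi'\ge\frac1{10}\epsilon^2(\delta(s)/\delta)^2$ everywhere, and that $\phi'\ge\frac1{10}\epsilon^2$ on $[L,L+1]$. Then
\[
\Theta=\sigma_s+ds\wedge b_s+\tau_\Gamma+d(\phi\lambda')
\]
satisfies (c).
\end{proof}

\subsection{Finding the curve}
\label{sec:proofobstruction}

We use the following consequence of the work of Taubes and the wall crossing formula \cite{mcduff,liliu}. Let $(Z,\Omega)$ be a closed symplectic four-manifold with $b^+=1$ and $b_1=0$, and let $A$ be a rational homology class with $A\cdot A>0$ and $\Omega(A)>0$. Then some positive multiple of $A$ is represented, for every tame almost complex structure, by a possibly nodal or disconnected holomorphic curve of bounded genus. The multiple and the genus bound depend only on the deformation class of $\Omega$ and on $A$.

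\begin{proof}[Proof of Theorem~\ref{thm:obstruction}.]
{\em Step 1.} We build a closed manifold. Add $\epsilon\,d(\chi(s)\lambda')$ to the form $\Theta$ of Lemma~\ref{lem:neck}, where $\chi$ increases from $0$ to $1$ on $[L,L+1]$. The result tames the same structure, and its top flux is $\sigma=\sigma_++\epsilon\,d\lambda'$. By Stokes' theorem, the integral of its square over the neck is
\begin{equation}
\label{eqn:volume}
\int_Y(b+\epsilon\lambda')\wedge(\sigma_-+\sigma)\le\epsilon(a+C\epsilon).
\end{equation}

Glue the filling $W_0$ to the bottom. To the top attach the linear collar from $\sigma$ to $N\,d\lambda'$, which is symplectic for large $N$. Continue in the symplectization to a large multiple of the round contact form, and collapse the Hopf fibers to a sphere $D$. We obtain a closed symplectic manifold $(Z,\Omega)$, diffeomorphic to a Hirzebruch surface, with $D\cdot D=2$ and $D\cdot E=0$. The filling and the cap do not depend on $L$.

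Choose finitely many disjoint symplectic balls of capacities $a_i$ in $W_0$, and of capacities $b_j$ in the cap. We choose them so that the integral of $\Omega^2$ over the rest of these two pieces is less than $\epsilon^2$. Choose a tame $J$ which is standard on the balls and is as in Lemma~\ref{lem:neck} on the neck. On $W_0$ and on the cap it can be taken independent of $L$.

Extending $J|_{W_0}$ by $J_-$ gives a $\lambda'$-admissible structure on $W$. Indeed $c_1=0$ because $E$ is a symplectic $(-2)$-sphere, and after adding $d(\phi\lambda')$ with $\phi$ rapidly increasing we can cut off the rest of $\Theta$. We take this structure to be generic outside the balls.

{\em Step 2.} Blow up the balls, with exceptional classes $E_i$ and $E_j'$. The resulting form $\h\hat\Omega$ tames the lift of $J$; see \cite{mp}. It is Poincar\'e dual to $A_1-A_0$, where
\[
A_1=\tfrac12\Omega(D)\,D-\sum b_jE_j',\qquad A_0=\tfrac12(1-\epsilon)E+\sum a_iE_i.
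\]
Put $Q_1=A_1\cdot A_1$ and $Q_0=-A_0\cdot A_0>0$. We have $A_0\cdot A_1=0$, and \eqref{eqn:volume} gives
\[
0<Q_1-Q_0=\int\hat\Omega^2\le\epsilon(a+C\epsilon).
\]
For $0<x<\sqrt{Q_1/Q_0}$, the class $A=A_1-xA_0$ has positive square and positive area, and $A\cdot E=x(1-\epsilon)$. As $x$ tends to $\sqrt{Q_1/Q_0}$,
\[
\frac{\hat\Omega(A)}{A\cdot E}\ \longrightarrow\ \frac{\sqrt{Q_0Q_1}-Q_0}{1-\epsilon}\ \le\ \frac{Q_1-Q_0}{2(1-\epsilon)}.
\]
Perturb $A$ to a rational class and pass to a multiple. We obtain an integral class $A$, independent of $L$, which is represented by a holomorphic curve $C_L$ for every $L$, and which satisfies
\[
\hat\Omega(A)\le\epsilon\,(a/2+C\epsilon)\,A\cdot E.
\]

{\em Step 3.} Since $\Theta$ tames $J$, the area of $C_L$ is at least the integral of $\epsilon\,d(\chi\lambda')$ over it. By Stokes' theorem,
\[
\int_{C_L\cap\{s=L+1\}}\lambda'\le(a/2+C\epsilon)\,A\cdot E.
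\]
The integral of $\lambda'$ over $C_L\cap\{s=s_0\}$ is nondecreasing in $s_0$, and it is bounded at the top by the area in the cap. So the curves $C_L$ have bounded genus, bounded area in the fixed pieces, and bounded Hofer energy in the two necks. Let $L\to\infty$ and apply \cite{behwz}. The bottom level of the limit projects to a union of curves in $W$. Their total intersection number with $E$ is $A\cdot E$, and their total action is at most $(a/2+C\epsilon)A\cdot E$. So one of them, say $C'$, satisfies
\begin{equation}
\label{eqn:ratio}
\A(C')\le(a/2+C\epsilon)\,|C'\cdot E|.
\end{equation}

{\em Step 4.} It remains to pass from $\lambda'$ to $\lambda$. By Lemma~\ref{lem:open}(d), Proposition~\ref{prop:break} applies to $\lambda'$. So we may assume that $C'$ is simple and immersed, with one puncture, at an orbit $\gamma'$ with $\rho(\gamma')<1$. Let $(\lambda_r,\gamma_r)$ be the deformation from $(\lambda',\gamma')$ to $(\lambda,\gamma'')$ given by Lemma~\ref{lem:open}(d).

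Far up the end, $C'$ is embedded and $C^1$ close to the cylinder over $\gamma'$. From there on, replace the symplectic form by $d(e^s\lambda_{r(s)})$, and replace $C'$ by the trace of the knots $\gamma_{r(s)}$. If $r(s)$ varies slowly, then the new form and the new surface are symplectic. So we can change $J$ on this region to a $\lambda$-admissible structure for which the new surface is holomorphic.

This curve is immersed and has one puncture, with $\op{CZ}\ge1$. It is therefore regular \cite{wendl}, and it persists under a small generic perturbation of $J$. Its intersection number with $E$ is that of $C'$, and its action is $(1+O(\delta^2))\A(C')$. By \eqref{eqn:ratio}, the theorem follows once $\epsilon$, and then $\delta$, are small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abe} A. Abbondandolo, G. Benedetti and O. Edtmair, {\em Symplectic capacities of domains close to the ball and Banach-Mazur geodesics in the space of contact forms}, Duke Math. J. 174 (2025).

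\bibitem{aek} A. Abbondandolo, O. Edtmair and J. Kang, {\em On closed characteristics of minimal action on a convex domain}, arXiv:2412.01777.

\bibitem{ako} S. Artstein-Avidan, R. Karasev and Y. Ostrover, {\em From symplectic measurements to the Mahler conjecture}, Duke Math. J. 163 (2014).

\bibitem{barraud} J.-F. Barraud, {\em Courbes pseudo-holomorphes \'equisinguli\`eres en dimension 4}, Bull. Soc. Math. France 128 (2000).

\bibitem{behwz} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, {\em Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem{ch} J. Chaidez and M. Hutchings, {\em Computing Reeb dynamics on 4d convex polytopes}, arXiv:2008.10111.

\bibitem{ct} J. Chaidez and S. Tanny, {\em The Pu inequality and the Viterbo conjecture with finite symmetry}, arXiv:2610.31906.

\bibitem{demailly} J.-P. Demailly, {\em Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection}, in Contributions to complex analysis and analytic geometry, Vieweg, 1994.

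\bibitem{edtmair} O. Edtmair, {\em Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. 34 (2024).

\bibitem{ghr} J. Gutt, M. Hutchings and V. G. B. Ramos, {\em Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{hko} P. Haim-Kislev and Y. Ostrover, {\em A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, {\em The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998).

\bibitem{hindex} M. Hutchings, {\em Lecture notes on embedded contact homology}, in Contact and symplectic topology, Springer, 2014.

\bibitem{hutchings} M. Hutchings, {\em An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA 119 (2022).

\bibitem{ht} M. Hutchings and C. H. Taubes, {\em Gluing pseudoholomorphic curves along branched covered cylinders II}, J. Symplectic Geom. 7 (2009).

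\bibitem{irie} K. Irie, {\em Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows}, J. Symplectic Geom. 19 (2021).

\bibitem{liliu} T.-J. Li and A.-K. Liu, {\em Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

\bibitem{mq} V. Mathai and D. Quillen, {\em Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).

\bibitem{mcduff} D. McDuff, {\em From symplectic deformation to isotopy}, in Topics in symplectic 4-manifolds, International Press, 1998.

\bibitem{mp} D. McDuff and L. Polterovich, {\em Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).

\bibitem{polar} OpenAI, {\em Symplectic balls in symmetric polar products}, preprint, 2026.

\bibitem{shev} V. Shevchishin, {\em Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.

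\bibitem{sullivan} D. Sullivan, {\em Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem{slp} {\em Symmetric Lagrangian products and the Viterbo conjecture}, arXiv:2612.18952.

\bibitem{viterbo} C. Viterbo, {\em Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000).

\bibitem{wendl} C. Wendl, {\em Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010).

\bibitem{super} C. Wendl, {\em Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198 (2023).

\bibitem{zehmisch} K. Zehmisch, {\em Holomorphic jets in symplectic manifolds}, J. Fixed Point Theory Appl. 17 (2015).

\end{thebibliography}

\end{document}
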